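\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bE}{\mathbf{E}}\newcommand{\bH}{\mathbf{H}}\newcommand{\bI}{\mathbf{I}}
\newcommand{\bJ}{\mathbf{J}}\newcommand{\bM}{\mathbf{M}}\newcommand{\bR}{\mathbf{R}}
\newcommand{\sE}{\mathsf{E}}\newcommand{\sJ}{\mathsf{J}}\newcommand{\sR}{\mathsf{R}}
\newcommand{\CX}{\mathcal{X}}\newcommand{\CY}{\mathcal{Y}}\newcommand{\CZ}{\mathcal{Z}}
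\newcommand{\CT}{\mathcal{T}}\newcommand{\CE}{\mathcal{E}}\newcommand{\CO}{\mathcal{O}}
\newcommand{\BD}{\mathbb{D}}\newcommand{\BP}{\mathbb{P}}\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}\newcommand{\BC}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fg}{\mathfrak{g}}
\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}\newcommand{\sm}{\sigma}
\newcommand{\vep}{\varepsilon}\newcommand{\vph}{\varphi}\newcommand{\ddc}{dd^c}

\title{The coercivity threshold in families of K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe how the coercivity threshold of the Mabuchi functional varies in a family of compact K\"ahler varieties with klt singularities. Over a disc, with the K\"ahler class allowed to move, it differs from a H\"older continuous function only by downward jumps, and the jumps exceeding a given size form a discrete set. When the classes come from a K\"ahler form on the total space, the threshold is lower semi-continuous for the analytic Zariski topology, over an arbitrary base. No projectivity is assumed. The proof replaces destabilizing geodesic rays by cohomological data of bounded complexity, which can be moved from one fibre to another.
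\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The existence problem for constant scalar curvature K\"ahler (cscK) metrics is governed by the growth of the Mabuchi functional $\bM$. Its coercivity yields a cscK metric on a compact K\"ahler manifold, by Chen--Cheng \cite{CC}. For varieties with klt singularities, existence results were obtained by Pan--T\^o--Trusiani \cite{PTT} in the smoothable case, by Pan--T\^o \cite{PT} (using \cite{BJT}) in the presence of a resolution of Fano type, and recently by Y.~Liu \cite{Liu} without such assumptions.

For moduli theory one needs to know how coercivity behaves in families, and one expects it to be a Zariski open condition. Donaldson \cite{Don} proved Zariski openness for K\"ahler--Einstein Fano manifolds with finite automorphism group. Blum--Liu \cite{BL} proved that the $\delta$-invariant is Zariski lower semi-continuous. Dervan \cite{Der} showed that the cscK condition is very general for polarized manifolds with finite automorphism group. All these arguments use a polarization. For singular K\"ahler varieties, the main theorem of \cite{PTT} states that the coercivity threshold is lower semi-continuous over a disc, in the Euclidean topology. It gives no upper bound on nearby thresholds and no information on distant fibres.

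In this article we obtain both, for fibres which may be singular and non-projective at the same time.

\subsection*{Structure of the coercivity threshold}
Let $(X,\om)$ be a normal compact K\"ahler variety with klt singularities. Its \emph{coercivity threshold} is
\[
\sm(X,\om):=\sup\{A\in\BR \mid \bM+A\bE \text{ is bounded below on } \CE^1_{\rm norm}(X,\om)\},
\]
where $\bE$ is the Monge--Amp\`ere energy and $\CE^1_{\rm norm}$ is the set of finite energy potentials with supremum zero. In a family we write $\sm_t=\sm(X_t,\om_t)$.

\begin{bigthm}\label{thmA}
Let $\pi:\CX\to\BD$ be a proper surjective holomorphic map from a normal $\BQ$-Gorenstein variety, and let $\om$ be a hermitian metric on $\CX$. Assume that for $t$ outside a closed discrete set $\Sigma\subset\BD$, the fibre $X_t$ is a normal variety with klt singularities and $\om_t=\om_{|X_t}$ is K\"ahler. Then there is a locally H\"older continuous function $\sm^*:\BD\to\BR$ such that
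\begin{enumerate}
\item $\sm_t\le\sm^*(t)$ for every $t\notin\Sigma$;
\item for each $\vep>0$, the set $\{t\notin\Sigma\mid\sm_t\le\sm^*(t)-\vep\}$ has no accumulation point in $\BD$;
\item if $\om$ is closed, then $\sm^*$ is constant.
\end{enumerate}
\end{bigthm}

The setting of \cite[Thm.~A]{PTT} is the case $\Sigma=\emptyset$, and the conclusion there is $\sm_0\le\liminf_{t\to0}\sm_t$. That inequality is one of our ingredients. Theorem~\ref{thmA} shows that the lower limit is a limit, and that this limit is H\"older continuous in the base point. It also shows that $t\mapsto\sm_t$ is continuous outside a countable set. The limit exists even at the fibres over $\Sigma$, on which nothing is assumed.

Both features of the statement occur. When $\BP^1\times\BP^1$ degenerates to the Hirzebruch surface $\mathbb F_2$, the threshold drops from $0$ to a negative value, since $\mathbb F_2$ has non-zero Futaki invariant. For a fixed curve of genus two with $\om_t=(1+|t|^2)\om_0$, the function $\sm_t=\sm_0/(1+|t|^2)$ is not constant.

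\subsection*{Zariski openness of coercivity}
The second example shows that sublevel sets of $\sm$ need not be analytic when the class moves. They are analytic when it does not.

\begin{bigthm}\label{thmB}
Let $\pi:\CX\to S$ be a proper morphism of reduced complex spaces and let $\om$ be a K\"ahler form on $\CX$. Assume that over a Zariski open set $S'\subset S$ the map $\pi$ is flat, with fibres normal varieties with klt singularities. Assume also that the relative canonical bundle of the smooth locus of $\pi$ over $S'$ extends to a $\BQ$-line bundle on $\CX$. Then for every $c\in\BR$ there is a closed analytic subset $Z\subset S$ with
\[
\{t\in S'\mid\sm_t\le c\}=Z\cap S'.
\]
\end{bigthm}

Taking $c=0$ and applying \cite{CC}, we get a global form of \cite[Thm.~C(i)]{PTT}.

\begin{bigcor}
In Theorem~\ref{thmB}, suppose that $S$ is irreducible and that $\bM$ is coercive on one fibre over $S'$. Then $\bM$ is coercive on every fibre outside a nowhere dense analytic subset of $S$, and each smooth fibre outside this subset has a cscK metric in $[\om_t]$.
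\end{bigcor}

We do not treat thresholds of fibres which are log canonical but not klt, and we do not claim that our H\"older exponent is optimal.

\subsection*{Strategy of the proof}
We show that an inequality $\sm\le c$ is witnessed, up to a small error, by finitely many intersection numbers on two blow-ups of $Y\times\BP^1$, where $Y$ resolves $X$. We call such data a \emph{certificate}. For a given error, the certificates of a convergent sequence of fibres can be chosen in a finite-dimensional analytic family. They can then be transported to other fibres.

Several ideas are borrowed. The approximation of a ray by multiplier ideals is due to Berman--Boucksom--Jonsson \cite{BBJ}, and the use of entropy to control it to C.~Li \cite{Li}. Divisorial measures are used as in Boucksom--Jonsson \cite{BJ2,BJ3}; for non-projective manifolds see \cite{MP,MPWN}. Deducing Zariski semi-continuity from a uniform approximation follows the pattern of \cite{BL}. As there is no space of sections to provide boundedness, we obtain it from cycle spaces, a degree bound of Ein--Lazarsfeld \cite{EL}, and an elementary case of the discrepancy bound of Trusiani and Boucksom \cite{Tru}. The transport argument adapts the deformation theorem of Demailly--P\u aun \cite{DP} to moving classes.

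\subsection*{Organization of the article}
\begin{itemize}
\item Section~\ref{s1} collects energy estimates and notation for families and models.
\item Section~\ref{s2} defines certificates and shows that they bound the threshold.
\item Section~\ref{s3} approximates destabilizing rays uniformly in the family.
\item Section~\ref{s4} proves the boundedness statement and constructs certificates.
\item Section~\ref{s5} transports certificates and proves Theorems~\ref{thmA} and~\ref{thmB}.
\end{itemize}

\section{Preliminaries}\label{s1}

We normalize $\ddc\log|z|^2=\delta_0$. Constants denoted by $C$ never depend on the fibre. Terms written $O(1)$ or $o(r)$ may depend on the fibre and on the models under consideration. They will disappear when we divide by a time parameter $r\to\infty$.

\subsection{Energy functionals}
Let $(X,\om)$ be as in the introduction, of dimension $n$ and volume $V$. Fix a projective log resolution $Y\to X$ and write $K_Y+\Delta$ for the pull-back of $K_X$, so that the coefficients of $\Delta$ are less than $1$. We regard all potentials as functions on $Y$, and set $\MA(u)=V^{-1}(\om+\ddc u)^n$.

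Let $\mu$ be an adapted probability measure, with Ricci form $\Theta$ satisfying $\pm\Theta\le C_0\om$. By \cite[\S4.1]{PTT}, up to an additive constant,
\[
\bM=\bH+\bR,\qquad \bR:=\bar s\,\bE-n\bE_\Theta,\qquad \bar s=nV^{-1}\Theta\cdot\om^{n-1}.
\]
Here $\bH(u)\ge0$ is the entropy of $\MA(u)$ with respect to $\mu$, and $\bE_\Theta$ is the twisted energy. The functional $\bR$ is translation invariant, and $|\bR(u)|\le -C\bE(u)$ for $u\le0$. Put
\[
\bI(u,v)=\int(u-v)(\MA(v)-\MA(u)),\qquad \bJ_v(u)=\bE(v)-\bE(u)+\int(u-v)\MA(v),
\]
and $\bJ=\bJ_0$. Then $\bJ(u)=\sup u-\bE(u)+O(1)$. We recall from \cite{BBEGZ} that
\begin{gather}
\tfrac1{n+1}\bI(u,v)\le\bJ_v(u)\le\bI(u,v),\qquad \bI(u,w)\le C\big(\bI(u,v)+\bI(v,w)\big),\label{IJ}\\
\int f\,\MA(u)\le\bH(u)+\log\int e^f d\mu.\label{ent}
\end{gather}
Throughout, $\alpha:=2^{-n}$.

\begin{lem}\label{holder}
Suppose $\bJ(u),\bJ(v),\bJ(w)\le\Lambda$, with $\Lambda$ large in terms of $(X,\om)$. Then
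\begin{gather}
\Big|\int w\,(\MA(u)-\MA(v))\Big|\le C\,\bI(u,v)^{1/2}\Lambda^{1/2},\label{h1}\\
|\bJ(u)-\bJ(v)|+|\bR(u)-\bR(v)|\le C\,\bI(u,v)^\alpha\Lambda^{1-\alpha}+O(1),\label{h2}
\end{gather}
where $C=C(n,C_0)$. The same holds with $\om$ replaced by any larger K\"ahler form on $Y$.
\end{lem}

\begin{proof}
By \cite[(1.37)]{BJ1}, see also \cite[\S1.2]{BJT}, potentials with $\bJ\le\Lambda$ satisfy
\[
\Big|\int(f-g)(\MA(u)-\MA(v))\Big|\le C\,\bI(f,g)^\alpha\,\bI(u,v)^{1/2}\Lambda^{1/2-\alpha}.
\]
This contains \eqref{h1}. For \eqref{h2}, normalize $\sup u=\sup v=0$. Take $f=\max(u,v)$ and $g\in\{u,v\}$, so that $\bI(f,g)\le\bI(u,v)$, and compare the measures $\MA(\frac{u+v}3)$ and $\MA(0)$. This gives
\[
\int|u-v|\MA(\tfrac{u+v}3)\le C\,\bI(u,v)^\alpha\Lambda^{1-\alpha}+O(1).
\]
The claim follows, since $3^n\MA(\frac{u+v}3)$ dominates all mixed measures of $u$, $v$ and $0$.
\end{proof}

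\begin{lem}\label{ray}
If $\sm(X,\om)<c$, there are potentials $(\vph_r)_{r\ge0}$ in $\CE^1_{\rm norm}$ such that $\Phi(x,\tau)=\vph_{-\log|\tau|^2}(x)$ extends to an $\om$-psh function on $Y\times\BD$, and
\[
\bE(\vph_r)=-r,\qquad \bM(\vph_r)\le cr+O(1),\qquad \bH(\vph_r)\le(c+C)r+O(1).
\]
\end{lem}

\begin{proof}
By \cite[Lem.~4.5]{PTT} there are bounded normalized $u_j$ with $\bM(u_j)\le-c\bE(u_j)-j$. Since $\bM\ge C\bE-O(1)$, we have $T_j:=-\bE(u_j)\to\infty$. The geodesic $(\vph^j_r)_{0\le r\le T_j}$ from $0$ to $u_j$ satisfies $u_j\le\vph_r^j\le0$ and $\bE(\vph^j_r)=-r$. Convexity of $\bM$ \cite[Prop.~4.7]{PTT} gives the two inequalities for $\vph^j_r$. Entropy sublevel sets are strongly compact and $\bM$ is strongly lower semi-continuous \cite[Props.~1.4, 4.6]{PTT}. We conclude by the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection{Families}\label{fam}
We shall work in one of two local settings.
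\begin{itemize}
\item[\bf(D)] The setting of Theorem~\ref{thmA}, over a small disc $S$ centred at $0$.
\item[\bf(K)] The setting of Theorem~\ref{thmB}, where $S$ is a small connected neighbourhood of a fixed closed ball in a manifold, and $S'\neq\emptyset$. We replace $\CX$ by the closure of $\pi^{-1}(S')$.
\end{itemize}
Choose a resolution $\CY\to\CX$ by blow-ups such that the preimage of the non-smooth locus of $\pi$ is an snc divisor. In (D), we include the central fibre in this divisor. Over a dense Zariski open set $S^\circ$, which is $S\setminus\{0\}$ in (D), the fibres $X_t$ are klt and $Y_t\to X_t$ is a simultaneous log resolution.

There is an effective divisor $\Gamma$ on $\CY$ with $-\Gamma$ ample over $\CX$. We may assume that it contains no fibre over $S^\circ$. For a small $a\in\BQ_{>0}$ and a suitable metric on $\CO(\Gamma)$, the function $\rho=a\log|s_\Gamma|^2\le0$ satisfies
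\begin{equation}\label{rho}
\om+\ddc\rho\ge\Om:=\om-\theta .
\end{equation}
Here $\theta$ is a curvature form of $a\Gamma$, and $\Om$ is hermitian on $\CY$ and K\"ahler on each $Y_t$, $t\in S^\circ$. The volumes $\int_{Y_t}\Om^n$ are bounded: they are continuous in (D) and constant in (K). The forms $\Theta_t$ are restrictions of one curvature form on $\CX$, so $C_0$ is independent of $t$. We usually omit the index $t$.

\begin{lem}\label{unif}
There are $p>1$, $\alpha_0\in(0,1)$ and $C$ such that the following hold for all $t\in S^\circ$.
\begin{enumerate}
\item $\mu$ has $L^p$ density on $Y_t$, and $\int e^{-\alpha_0(u-\sup u)}d\mu=O(1)$ for all $\om$-psh $u$.
\item $\log\int e^{-ku}d\mu\le -Ck^{n+1}\bE(u)+O(1)$ for $k\ge1$ and $0\ge u\in\CE^1$.
\item $\bE(\max(\lambda\rho,-b))\ge-n\lambda b-O(1)$ for $0<\lambda\le1$ and $b>0$.
\item $|\sm_t|\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
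(i) The coefficients of $\Delta$ do not depend on $t$, which gives $p$. View $\om+\ddc u$ as a closed positive current on $\CY$ supported on $Y_t$. Its mass is uniformly bounded, hence so are its Lelong numbers. Now apply the Skoda--Zeriahi theorem on $Y_t$ and H\"older's inequality.

(ii) This is the Moser--Trudinger inequality of \cite{DGL,DL}. We recall the argument in order to track $C$. We may take $u$ bounded. Let $b=k/\alpha_0$ and let $\psi$ be the largest $\om$-psh function below $bu$. Then $\MA(\psi)$ is carried by $\{\psi=bu\}$, where it is at most $b^n\MA(u)$. Hence
\[
-\sup\psi\le b^{n+1}\int(-u)\MA(u)\le-(n+1)b^{n+1}\bE(u).
\]
Apply (i) to $\psi$.

(iii) For $v=\max(\lambda\rho,-b)$ we have $\bE(v)\ge\int v\MA(v)$ and $\MA(v)\ge(1-\lambda)^n\MA(0)$. The remaining mass of $\MA(v)$ is at most $n\lambda$.

(iv) The lower bound follows from $\bH\ge0$. For the upper bound, use a fixed finite family of local embeddings of $\CX$, and let $z$ be ambient coordinates centred at a general point of $X_t$. With a cut-off function $\chi$ and a small $\lambda>0$ independent of $t$, the functions $u_r=\lambda\chi\log(|z|^2+e^{-r})$ are $\om$-psh. They satisfy $\bH(u_r)\le nr+O(1)$, while $\bJ(u_r)/r\to\lambda^{n+1}/((n+1)V)$ by \eqref{slope} below.
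\end{proof}

\subsection{Models}
A \emph{flag ideal} is a coherent ideal $\fa=\sum_j\fa_j\tau^j$ on $Y\times\BP^1$ cosupported in $\{\tau=0\}$, where the $\fa_j$ are ideals on $Y$. A \emph{model} is a $\BC^*$-equivariant projective modification $\CT\to Y\times\BP^1$, isomorphic over $\{\tau\ne0\}$, with $\CT$ smooth. We require that the central fibre $\CT_0=\sum b_FF$ and the strict transform of $\Delta\times\BP^1$ together have snc support. We denote by $A_F$ the log discrepancy of $F$ for the pair $(Y\times\BP^1,\Delta\times\BP^1+Y\times0)$. Near $\CT_0$,
\begin{equation}\label{vol}
\mu\wedge\frac{i\,d\tau\wedge d\bar\tau}{|\tau|^2}\ \asymp\ |s_\Delta|^{-2}\prod_F|s_F|^{2A_F-2}\,dV_\CT ,
\end{equation}
where $s_\Delta$ refers to the strict transform. On a sufficiently high model, $\fa\CO_\CT=\CO(-E(\fa))$. We identify classes and divisors with their pull-backs; this does not affect nefness \cite{Pau}.

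For an $\BR$-divisor $D=\sum d_FF$ supported on $\CT_0$, let $g_D=\sum d_F\log|s_F|^2$, the functions $|s_F|$ being $S^1$-invariant. Let $g_{D,r}$ be its restriction to the fibre $Y$ over $\tau=e^{-r/2}$. We say that $D$ is \emph{$\om$-nef} if $D\ge0$ and $N:=[\om]-D$ becomes nef after adding a large multiple of $\CT_0$. We set
\[
\sE(D)=\frac{N^{n+1}}{(n+1)V},\qquad \sJ(D)=-\frac{D\cdot\om^n}V-\sE(D),\qquad \sR(D)=\bar s\,\sE(D)-\frac{\Theta\cdot N^n}V.
\]
Since $\om^{n+1}=\Theta\cdot\om^n=0$ on $\CT$,
\begin{equation}\label{expand}
-N^{n+1}=\sum_{j=0}^nD\cdot N^j\cdot\om^{n-j},\qquad -\Theta\cdot N^n=\sum_{j=0}^{n-1}D\cdot\Theta\cdot N^j\cdot\om^{n-1-j}.
\end{equation}

Let $u_r=g_{D,r}+O(1)$ be $\om$-psh, and let $D_1$ be any divisor supported on $\CT_0$. Then, as $r\to\infty$,
\begin{equation}\label{slope}
\frac1r(\bE,\bJ,\bR)(u_r)\to(\sE,\sJ,\sR)(D),\qquad \frac1r\int g_{D_1,r}\MA(u_r)\to-\frac{D_1\cdot N^n}V .
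\end{equation}
With $g_{D,r}$ in place of $u_r$, this is the slope formula for energy pairings \cite[Thm.~B]{SD}. Replacing the entries of a pairing one at a time by $u_r$ changes it by $O(1)$. Indeed, each factor is a difference of closed positive currents whose classes do not depend on $r$.

\section{A cohomological bound for the threshold}\label{s2}

\begin{defn}
A \emph{certificate} for $(X,\om)$, of slope $c$ and error $\vep$, consists of models $\CT'\to\CT$, of $\om$-nef divisors $D=\sum d_FF$ on $\CT$ and $D'$ on $\CT'$, and of weights $\nu_F\ge0$ with sum $1$ on the components $F$ of $\CT_0$. With $N'=[\om]-D'$ and $e':=\sE(D')+V^{-1}D'\cdot N'^n$, we require
\begin{align}
&-\sE(D)\le1+\vep,\qquad-\sE(D')\le1+\vep,\qquad|\sJ(D)-1|\le\vep,\tag{C1}\\
&\nu_F\le e^\vep\, V^{-1}b_F\,F\cdot N'^n\quad\text{for all }F,\tag{C2}\\
&e'\le\sE(D)+\textstyle\sum\nu_Fd_F/b_F+\vep,\tag{C3}\\
&\textstyle\sum\nu_FA_F/b_F+\sR(D)\le c+\vep.\tag{C4}
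\end{align}
\end{defn}

The weights $\nu_F$ describe a measure whose entropy is read on $\CT$. The divisor $D'$ bounds the energy of this measure from above. Condition (C3) then says that $D$ is almost its potential.

\begin{prop}\label{crit}
There are $\vep_0,C>0$, depending only on $n$ and $C_0$, with the following property. If $(X,\om)$ has a certificate of slope $c$ and error $\vep\le\vep_0$, then
\[
\sm(X,\om)\le c+C(1+|c|)\vep^\alpha.
\]
\end{prop}

\begin{proof}
\noindent{\bf Step 1: potentials for nef divisors.}
Fix a K\"ahler form $\om_Y$ on $Y$ and an effective divisor $G$ supported on $\CT'_0$ such that $[\om_Y]-G$ is K\"ahler modulo $\CT'_0$. Let $\om_\delta=\om+\delta\om_Y$, with volume $V_\delta$. The class $[\om_\delta]-(D+\delta G)$ is K\"ahler modulo $\CT'_0$. So there are smooth $\om_\delta$-psh functions
\[
v_r=g_{D+\delta G,r}+O(1)\le g_{D,r}+O(1).
\]
Define $v'_r$ in the same way from $D'$.

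Let $u_r$ be the largest $\om$-psh function below $v_r$. Both functions are bounded by $Lr+O(1)$ in absolute value, with $L$ independent of $\delta\le1$. Since $\MA(u_r)$ is carried by $\{u_r=v_r\}$,
\[
\int(v_r-u_r)(\om_\delta+\ddc u_r)^n\le2Lr(V_\delta-V)+O(1).
\]
This integral controls both $\bE(v_r)-\bE(u_r)\ge0$ and $\bI(u_r,v_r)$, computed for $\om_\delta$. Passing from $\om_\delta$ to $\om$ changes the energies of $u_r$ by at most a constant times $\delta Lr$. By \eqref{h2} and \eqref{slope} for $\om_\delta$, we can therefore fix $\delta$ so that for large $r$,
\begin{equation}\label{ur}
u_r\le g_{D,r}+O(1),\qquad \big|r^{-1}(\bE,\bJ,\bR)(u_r)-(\sE,\sJ,\sR)(D)\big|\le\vep .
\end{equation}

\noindent{\bf Step 2: the competitors.}
Near a general point of each $F$, choose coordinates $(z_0,z')$ on $\CT$ with $\tau=z_0^{b_F}$, and a small ball $B$ in the $z'$-space. For $r\ge r_0$, let $\nu_{F,r}$ be the image in $Y$ of the normalized Lebesgue measure on $\{|z_0|^{2b_F}=e^{-r}\}\times B$. It has bounded density.

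Put $\nu_r=\sum\nu_F\nu_{F,r}$. By \cite{EGZ} there is a bounded $\om$-psh function $w_r$ with $\MA(w_r)=\nu_r$ and $\sup w_r=0$. By \eqref{vol}, on each slice $\{z_0\}\times B$ the measure $\mu$ is comparable to $e^{-rA_F/b_F}dV(z')$. Convexity of the entropy gives the first of the following two relations, and the second is immediate:
\begin{equation}\label{Hw}
\bH(w_r)\le r\sum\nu_FA_F/b_F+O(1),\qquad \int g_{D,r}\,d\nu_r=-r\sum\nu_Fd_F/b_F+O(1).
\end{equation}

By \eqref{ent} and Skoda integrability, $-\bE(w_r)\le\int(-w_r)d\nu_r=O(r)$. So along some sequence $r_j\to\infty$ we have
\[
r^{-1}\bE(w_r)\to e,\qquad r^{-1}\int w_r\,d\nu_{F,r}\to-x_F\le0\quad\text{whenever }\nu_F>0.
\]
Set $x_F=0$ when $\nu_F=0$. Then $r_j^{-1}\bJ_{w_{r_j}}(0)\to e_*:=e+\sum\nu_Fx_F$.

\smallskip
\noindent{\bf Step 3: we show that $e_*\le e'+C\vep$.}
Let $(W^j_s)_{0\le s\le r_j}$ be the geodesic from $0$ to $w_{r_j}$. It has supremum zero at each time, and its energy is linear in $s$. After extraction, the $W^j$ converge in $L^1_{\rm loc}(Y\times\BD^*)$, and on almost every slice, to an $S^1$-invariant $\om$-psh function $W\le0$. Upper semi-continuity of $\bE$ gives $\bE(W_s)\ge es$.

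The quantity $\int W^j_s\,d\nu_{F,s}$ is the mean of $W^j$ over $\{|z_0|^{2b_F}=e^{-s}\}\times B$. It is convex in $s$, up to a bounded term coming from a local potential of $\om$. It is also non-positive at $s=r_0$. Letting $j\to\infty$, we get
\[
\int W_s\,d\nu_{F,s}\le-x_Fs+O(1).
\]
Hence the extension of $W$ across $\CT_0$ satisfies $\om+\ddc W\ge[D_x]$, where $D_x=\sum b_Fx_FF$. It follows that $W\le g_{D_x}+O(1)$.

Replace $W_s$ by $\max(W_s,-Ls)$ with $L\ge\max x_F$. This preserves the last inequality and the lower bound on the energy. Concavity of the energy for $\om_\delta$ now gives
\[
\bE_{\om_\delta}(W_s)\le\bE_{\om_\delta}(v'_s)+\int(g_{D_x,s}-v'_s)\MA_{\om_\delta}(v'_s)+O(1).
\]
Divide by $s$, let $s\to\infty$ using \eqref{slope}, and then let $\delta\to0$. Since $|W_s|\le Ls$, we obtain
\[
e\le e'-V^{-1}D_x\cdot N'^n\le e'-\exp(-\vep)\sum\nu_Fx_F,
\]
the second inequality being (C2).

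By \eqref{IJ}, $\sum\nu_Fx_F=\lim r_j^{-1}\bI(w_{r_j},0)\le(n+1)e_*$. Thus $e_*\le e'+(n+1)\vep e_*$. Finally $e'\le n(1+\vep)$ by \eqref{expand} and (C1), and the claim follows.

\smallskip
\noindent{\bf Step 4: conclusion.}
For $r=r_j$ large, Step 3, \eqref{ur}, \eqref{Hw} and (C3) give
\[
\bJ_{w_r}(u_r)=\bJ_{w_r}(0)-\bE(u_r)+\int u_r\,d\nu_r\le C\vep r.
\]
By \eqref{IJ}, $\bI(u_r,w_r)\le C\vep r$ and $\bJ(w_r)\le Cr$. Using \eqref{h2}, \eqref{ur}, \eqref{Hw}, (C1) and (C4), we find
\[
|\bJ(w_r)-r|\le C\vep^\alpha r,\qquad \bM(w_r)\le(c+C\vep^\alpha)r.
\]
Since $r_j\to\infty$, this bounds the threshold as stated.
\end{proof}

\section{Uniform approximation of destabilizing rays}\label{s3}

We work in setting (D) or (K). A flag ideal $\fa$ on $Y_t\times\BP^1$ \emph{has size $q$} if the class
\[
q([\Om]+\CT_0)-E(\fa)
\]
is nef. Our aim is to approximate a ray by an ideal whose size does not depend on $t$.

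\subsection{Regularization in families}
The manifolds $Y_t$ may degenerate. We therefore run Demailly's gluing construction \cite[\S3]{Dem} with balls of the total space.

\begin{lem}\label{dem}
For each $\eta>0$ there is $m_0$ such that the following holds for all $m\ge m_0$, all $t\in S^\circ$ and every $\om$-psh function $\Phi$ on $Z=Y_t\times\BD$. There is an $(\om+\eta\Om)$-psh function $U_m$ on $Y_t\times\BD_{1/2}$ with
\[
U_m=\tfrac1m\log|\mathcal I(m\Phi)|^2+O(1),\qquad \Phi\le U_m+O(1).
\]
Here $\mathcal I(m\Phi)$ is the ideal of germs $f$ with $|f|^2e^{-m\Phi}$ integrable.
\end{lem}

\begin{proof}
Let $\Om'=\Om+\ddc|\tau|^2$ and fix $\eta'>0$. Using a fixed finite atlas, cover $\CY\times\overline\BD_{1/2}$ by finitely many coordinate balls $B_a$ of radius $\delta\le\eta'$. For small $\delta$ there are hermitian quadratic forms $q_a$ with $\om\le\ddc q_a\le\om+2\eta'\Om'$ on $3B_a$.

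Equip $K_Z\simeq K_{\CY\times\BD}|_Z$ with the restriction of a fixed metric. Let $\beta_a(x)$ be the supremum of $|f(x)|^2$ over holomorphic $(n+1)$-forms $f$ on $Z\cap3B_a$ with $\int|f\wedge\bar f|\,e^{-m(\Phi+q_a)}\le1$. Put $u_a=\frac1m\log\beta_a-q_a$. Then
\[
\ddc u_a\ge-\om-(2\eta'+C/m)\Om'.
\]
As in \cite{Dem}, $u_a$ has the required singularities on $2B_a$, and $\Phi\le u_a+O(1)$ by the Ohsawa--Takegoshi theorem. These $O(1)$ terms may depend on $t$. Only the following comparison has to be uniform.

Let $x\in Z\cap2B_a\cap2B_b$, and let $z$ be the coordinates of $B_b$. By Taylor's formula there is a holomorphic polynomial $h$ such that $q_b-q_a-\operatorname{Re}h$ vanishes at $x$ and is bounded by $C\eta'\delta^2$ on a ball $B(x,\delta/C)\subset3B_a\cap3B_b$. Let $\chi$ be a cut-off function on this ball, equal to $1$ on the ball of half the radius. Let $f$ be extremal for $\beta_a(x)$.

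On the Stein manifold $Z\cap3B_b$, solve $\bar\partial v=\bar\partial\chi\wedge fe^{mh/2}$ with H\"ormander's estimate for the weight
\[
m(\Phi+q_b)+(n+1)\log(|z-x|^2/\delta^2)+|z-x|^2/\delta^2.
\]
For forms of top holomorphic degree this estimate does not involve the geometry of $Z$. The weight forces $v(x)=0$. The holomorphic form $\chi fe^{mh/2}-v$ has squared norm at most $Ce^{Cm\eta'\delta^2}$ for the weight $m(\Phi+q_b)$. Hence
\[
u_a(x)\le u_b(x)+C'\eta'\delta^2\qquad\text{as soon as }m\eta'\delta^2\ge1.
\]

Choose cut-off functions $\chi_a$ compactly supported in $2B_a$, equal to $1$ on $B_a$, with $\ddc\chi_a\ge-C\delta^{-2}\Om'$. By the comparison, the function
\[
x\mapsto\max_{a:\,x\in2B_a}\big(u_a(x)+2C'\eta'\delta^2\chi_a(x)\big)
\]
is $(\om+C\eta'\Om')$-psh. Take $C\eta'\le\eta$ and add $\eta|\tau|^2$.
\end{proof}

\subsection{Approximation in energy}``For most $r$'' will mean for all $r>0$ outside a set of finite Lebesgue measure.

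\begin{prop}\label{approx}
Given $c$ and $\vep\in(0,1)$, there is $q$ with the following property. For any $t\in S^\circ$ and any ray $(\vph_r)$ on $X_t$ as in Lemma~\ref{ray}, there are a flag ideal $\fa$ of size $q$, an $\om$-nef positive multiple $D$ of $E(\fa)$, and $\om$-psh functions $u_r=g_{D,r}+O(1)$ such that, for most $r$,
\[
\bE(u_r)\ge-(1+\vep)r,\qquad\bI(u_r,\vph_r)\le\vep r.
\]
\end{prop}

\begin{proof}
We use parameters $k,L,\eta,m$, to be chosen in this order, with $\eta\in\BQ\cap(0,1)$ and $L,m$ integers. Let $U_m$ be given by Lemma~\ref{dem}. The ideal $\mathcal I(m\Phi)$ is $S^1$-invariant, so after averaging we may assume that $U_m$ is invariant too. By \eqref{rho},
\[
U:=\max\big\{(1-\eta)U_m+\eta\rho,\ L\log|\tau|^2\big\}
\]
is $\om$-psh. It equals $\frac1{q_1}\log|\fa|^2+O(1)$ for a flag ideal $\fa$, where $q_1$ is a common denominator of the exponents, independent of $t$.

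Let $D=E(\fa)/q_1$ and let $u_r$ be the slices of $U$. Gluing $U$ with $(L+1)\log|\tau|^2+\text{const}$ by a maximum, we see that $[\om]-D+(L+1)\CT_0$ contains a positive current with bounded potentials. This class is thus nef. As $\om\le C\Om$, the size of $\fa$ is bounded in terms of the parameters.

\smallskip
\noindent{\bf Step 1: upper bound.}
We have
\[
u_r-\vph_r\le(U_{m,r}-\vph_r)_++\eta|\vph_r|+(-Lr-\vph_r)_+ .
\]
The function $e^{m(U_m-\Phi)}$ is integrable near $\{\tau=0\}$. Hence $\int_Ye^{m(U_{m,r}-\vph_r)}dV\le e^r$ for most $r$. By H\"older's inequality, Lemma~\ref{unif}(i) and \eqref{ent}, the first term has integral at most $Cr/m+O(1)$ against $\MA(\vph_r)$.

The second term has integral at most $(n+1)\eta r$.

Choose $L\ge Ck^n$. Then $\int e^{k(-Lr-\vph_r)_+}d\mu=O(1)$ by Lemma~\ref{unif}(ii). By \eqref{ent}, the third term has integral at most $Cr/k+O(1)$. Altogether, for most $r$,
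\begin{equation}\label{up}
\int(u_r-\vph_r)\MA(\vph_r)\le C(m^{-1}+\eta+k^{-1})r+O(1).
\end{equation}

\noindent{\bf Step 2: lower bound.}
Put $\psi_r=\max(\vph_r,-Lr)$ and $\rho_r=\max(\sqrt\eta\rho,-Lr/\sqrt\eta)$. Since $U_m\ge\Phi-O(1)$,
\[
u_r+O(1)\ \ge\ (1-\eta)\psi_r+\sqrt\eta\rho_r-\eta Lr\ \ge\ (1-\sqrt\eta)\psi_r+\sqrt\eta\rho_r-\sqrt\eta Lr .
\]
By Lemma~\ref{unif}(iii), $\bE(\rho_r)\ge-nLr-O(1)$. Concavity and monotonicity of $\bE$ give
\begin{equation}\label{low}
\bE(u_r)\ge\bE(\vph_r)-(n+1)\sqrt\eta Lr-O(1).
\end{equation}

Adding \eqref{up} and \eqref{low} bounds $\bJ_{\vph_r}(u_r)$, and hence $\bI(u_r,\vph_r)$. It suffices to take $k$ large, then $\eta$ small in terms of $L$, and then $m$ large.
\end{proof}

The next lemma lets us test Monge--Amp\`ere measures against functions which are only $\Om$-psh.

\begin{lem}\label{test}
Let $\vep\in(0,1)$ and let $r$ be large. Let $u,v$ be $\om$-psh with $\bJ(u),\bJ(v)\le3r$ and $\bI(u,v)\le\vep r$. If $\psi$ is $\Om$-psh and $-r\le\psi\le0$, then
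\[
\Big|\int\psi\,(\MA(u)-\MA(v))\Big|\le C\vep^{1/4}r.
\]
\end{lem}

\begin{proof}
Let $b=\vep^{-1/2}$. The functions $f=\max(\psi+\rho,-(b+1)r)$ and $g=\max(\rho,-(b+1)r)$ are $\om$-psh. By \eqref{h1}, the estimate holds with $f-g$ in place of $\psi$. The function $f-g$ has values in $[-r,0]$ and equals $\psi$ outside $\{\rho<-br\}$.

It remains to bound the mass of that set. By Lemma~\ref{unif}(iii), $w=\max(b^{-1/2}\rho,-b^{1/2}r)$ satisfies $\bJ(w)\le nr+O(1)$. So $\int(-w)\MA(u)\le Cr$ by \eqref{h1}, and $\MA(u)(\{\rho<-br\})\le Cb^{-1/2}$. The same holds for $v$.
\end{proof}

\section{Boundedness in families}\label{s4}

Fix points $t_i\in S^\circ$, indexed by a set with an ultrafilter, and converging in $S$. In (K) we take the limit in the fixed ball. Limits are taken along the ultrafilter, and ``almost all $i$'' refers to it.

\subsection{Parameter spaces}
A \emph{parameter space} is a connected complex manifold $P$ with a holomorphic map to $S$ and convergent lifts $p_i\in P$ of almost all $t_i$. We require that any nowhere dense analytic subset of $P$ misses almost all $p_i$.

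We use two versions of this notion. A \emph{local} parameter space is a germ at $\lim p_i$. A \emph{proper} one, used only in (K), is proper over $S$ and is regarded as a germ along the preimage of the fixed closed ball. In both cases we shrink representatives freely, and analytic subsets are understood as germs.

\begin{lem}\label{param}
Let $Q\to S$ be a reduced complex space with convergent lifts $q_i$ of the $t_i$. There is a local parameter space $P$ with a map $P\to Q$ over $S$ sending $p_i$ to $q_i$. If $Q$ is proper over $S$, there is also a proper one.
\end{lem}

\begin{proof}
A resolution of $Q$ is proper over $Q$, so the $q_i$ have convergent lifts to it. Among all manifolds over $Q$ with convergent lifts (and proper over $S$, in the second case), take a connected one of minimal dimension. If almost all $p_i$ lay in a nowhere dense analytic subset, a resolution of that subset would contradict minimality.
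\end{proof}

For a parameter space $P$, let $\CY_P$ be a log resolution, by blow-ups, of the main component of $\CY\times_SP$. We take it to be an isomorphism over $S^\circ$.

We shall use two facts on relative cycle spaces \cite{BM,Fuj}. Cycles of bounded volume contained in a compact set form a relatively compact subset (Bishop's theorem). For a proper map carrying a closed $(1,1)$-form which is positive along the fibres, the volume is locally constant, so the connected components of the relative cycle space are proper over the base.

\subsection{Ideals of bounded size}
Recall that the \emph{Rees divisors} of an ideal $\fa$ are the components $E_j$ of the divisor $E=\sum r_jE_j$ which it defines on its normalized blow-up. The integral closure of $\fa$ is $\{f\mid\operatorname{ord}_{E_j}f\ge r_j\text{ for all }j\}$.

\begin{lem}\label{rees}
Let $\fa\ne0$ be an ideal on a compact K\"ahler manifold $(Z,\kappa)$ of dimension $d$, with $[\kappa]-E$ nef on a resolution. Let $Z_j\subset Z$ be the centre of $E_j$, and $A_Z(E_j)$ its log discrepancy. Then
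\[
\sum_jr_j\int_{Z_j}\kappa^{\dim Z_j}\le\int_Z\kappa^d,\qquad A_Z(E_j)\le d\,r_j .
\]
\end{lem}

\begin{proof}
For the first inequality we follow \cite{EL}. With $N=[\kappa]-E$,
\[
\kappa^d\ge\kappa^d-N^d=\sum_{k=0}^{d-1}E\cdot\kappa^k\cdot N^{d-1-k}\ge\sum_jr_j\,E_j\cdot\kappa^{\dim Z_j}\cdot N^{d-1-\dim Z_j}.
\]
On a general fibre of $E_j\to Z_j$, the class $N$ is that of the ample line bundle $\CO(-E)$. Its degree there is at least one.

For the second inequality (compare \cite{Tru}), work at a general point of $E_j$, where some local section $f_1$ of $\fa$ generates $\CO(-E)$. The quotients $f/f_1$ with $f\in\fa$ define a finite map. So there are $f_2,\dots,f_d\in\fa$ such that the $y_k=f_k/f_1$ are coordinates on $E_j$. Then
\[
df_1\wedge\dots\wedge df_d=f_1^{d-1}\,df_1\wedge dy_2\wedge\dots\wedge dy_d
\]
vanishes to order exactly $dr_j-1$ along $E_j$. This form is pulled back from $Z$, so it vanishes to order at least $A_Z(E_j)-1$.
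\end{proof}

\begin{prop}\label{bdd}
Let $\fa_i$ be flag ideals on $Y_{t_i}\times\BP^1$, all of size $q$. Then there are a local parameter space $P$ and a flag ideal $\mathfrak A$ on $\CY_P\times\BP^1$ whose restriction over $p_i$ is the integral closure of $\fa_i$, for almost all $i$. In (K), $P$ can be chosen proper instead. One space $P$ can be chosen for finitely many such collections of ideals.
\end{prop}

\begin{proof}
Compact subvarieties of $\CY\times\BP^1$ have volume bounded below, by Lelong's theorem. By Lemma~\ref{rees}, the number of Rees divisors $E_{i,j}$ of $\fa_i$, their multiplicities $r_j$ and their log discrepancies on $Y_{t_i}\times\BP^1$ are bounded. We may assume that these integers do not depend on $i$.

Suppose we are given a parameter space $P$ and a smooth projective modification $\CZ\to\CY_P\times\BP^1$. To start, take $P$ from Lemma~\ref{param} with $Q=S$, and $\CZ=\CY_P\times\BP^1$. For almost all $i$, the fibre $Z_i$ over $p_i$ is a smooth modification of $Y_{t_i}\times\BP^1$.

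Add curvature forms of relatively ample line bundles to a large multiple of $\Om+\om_{\rm FS}$. This gives a form $\kappa$ on $\CZ$ which is positive along the fibres, K\"ahler on $Z_i$, and at least $q(\Om+\om_{\rm FS})$ there. It is closed in (K). The volumes $\int_{Z_i}\kappa^{n+1}$ are bounded. Indeed, after adding a form pulled back from $P$ near $\lim p_i$, $\kappa$ becomes a hermitian metric. By Hironaka's flattening theorem, the general fibres of $\CZ\to P$ belong to an analytic family of cycles over a proper modification of $P$.

Each $E_{i,j}$ is also a Rees divisor of $\fa_i\CO_{Z_i}$, because the normalized blow-up of this ideal dominates that of $\fa_i$. By Lemma~\ref{rees}, the centres of the $E_{i,j}$ on $Z_i$ have bounded volume. They therefore converge in the relative cycle space of $\CZ/P$.

Apply Lemma~\ref{param} to the connected component of a fibre product of such cycle spaces which contains the limit. We obtain a new parameter space over $P$, and reduced analytic subsets $\mathcal V_j$ of the pulled back family whose fibres over the new points $p_i$ are these centres.

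Now resolve the main component of the pulled back family and principalize the ideals of the $\mathcal V_j$. For almost all $i$, the new fibre $Z_i'\to Z_i$ is a smooth modification on which the preimage of each centre is a divisor. If the centre of $E_{i,j}$ on $Z_i$ has codimension at least two, this divisor is exceptional. In that case
\[
A_{Z'_i}(E_{i,j})\le A_{Z_i}(E_{i,j})-1.
\]
Log discrepancies are positive integers which never increase in this process. So after finitely many repetitions, each $E_{i,j}$ is a divisor on $Z_i$ and is the fibre of $\mathcal V_j$.

Let $\mathfrak A_k\subset\CO_{\CY_P}$ be the ideal of germs $f$ such that the pull-back of $f\tau^k$ lies in $\prod_j\mathcal I_{\mathcal V_j}^{r_j}$. It is the kernel of a morphism of coherent sheaves. By generic flatness and base change, its formation commutes with restriction to the fibres over a dense Zariski open subset of $P$. With $r=\max r_j$, the ideal
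\[
\mathfrak A=\sum_{k<r}\mathfrak A_k\tau^k+(\tau^r)
\]
has the required property. For several collections, treat all their Rees divisors together.
\end{proof}

Functorial principalization of $\tau\mathfrak A$, taking $\Delta$ into account, gives an equivariant projective modification of $\CY_P\times\BP^1$. Over a dense Zariski open set $P^\circ\subset P$, it is a smooth family of models on which all the divisors involved are relatively snc.

\subsection{Construction of certificates}
A certificate \emph{has size $q$} if there are flag ideals $\fg,\fa,\fa'$ of size $q$ such that $\CT$ is the normalized blow-up of $\fg$, and $D,D'$ are positive multiples of $E(\fa),E(\fa')$. The choice of $\CT'$ is immaterial.

\begin{prop}\label{exist}
Suppose $\sm_{t_i}<c$ for almost all $i$, and let $\vep>0$. There is $q$ such that almost all $X_{t_i}$ have a certificate of slope $c$, error $\vep$ and size $q$.
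\end{prop}

\begin{proof}
On each fibre take a ray $(\vph_r)$ from Lemma~\ref{ray}. Let $\vep_1>0$ be small.

\smallskip
\noindent{\bf Step 1: the first approximation.}
Proposition~\ref{approx} with error $\vep_1$ gives $\fa$, $D$ and $u_r$. By Proposition~\ref{bdd}, we may take the models $\CT$ carrying $D$ to be fibres of a single modification of $\CY_P\times\BP^1$.

On its total space, choose an effective invariant divisor $G$ over $\{\tau=0\}$ with $-G$ relatively very ample. The divisor $K=\sum A_FF$ also comes from the total space. Replacing $G$ by a multiple, we may assume that $-G-K$ is relatively ample as well. Hence there is $C_1$ such that, for almost all $i$, the classes
\[
C_1([\Om]+\CT_0)-G\qquad\text{and}\qquad C_1([\Om]+\CT_0)-G-K
\]
are K\"ahler on $\CT$, and $0\le G\le G+K\le(C_1-1)\CT_0$. In particular $\CT$ is the normalized blow-up of a flag ideal $\fg$ of size $C_1$.

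For large $r$, both $g_{G,r}/C_1$ and $g_{G+K,r}/C_1$ are, up to $O(1)$, $\Om$-psh functions with values in $[-r,0]$. So Lemma~\ref{test} applies to $g_{K,r}$, at the cost of a factor $2C_1$.

\smallskip
\noindent{\bf Step 2: the second approximation.}
Choose $\vep_2\le\vep_1$ with $C_1\vep_2^{1/4}\le\vep_1$. Proposition~\ref{approx} with error $\vep_2$ gives $\fa'$, $D'$ and $u'_r$, again of bounded size. Define
\[
\nu_F:=V^{-1}b_F\,F\cdot N'^n .
\]
These weights are non-negative, have sum $1$, and satisfy (C2).

Since $\bJ(\vph_r)=r+O(1)$, the estimate \eqref{h2} and the slope formula \eqref{slope} give (C1) with error $C\vep_1^\alpha$. They also give, for most $r$,
\begin{equation}\label{Rc}
r\,\sR(D)\le\bR(\vph_r)+C\vep_1^\alpha r .
\end{equation}
By \eqref{slope} and \eqref{IJ},
\[
e'-\sE(D)-\sum\nu_Fd_F/b_F=\lim r^{-1}\bJ_{u'_r}(u_r)\le C\vep_1,
\]
which is (C3).

By \eqref{vol}, the function $|\tau|^{2\vep_1}e^{-g_K}$ is integrable for $\mu\wedge i\,d\tau\wedge d\bar\tau/|\tau|^2$ near $\CT_0$. So $\log\int e^{-g_{K,r}}d\mu\le\vep_1r$ for most $r$. Using \eqref{slope}, Lemma~\ref{test} and \eqref{ent} in turn, we get for most $r$
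\begin{align*}
r\sum\nu_FA_F/b_F&=\int(-g_{K,r})\MA(u'_r)+o(r)\\
&\le\int(-g_{K,r})\MA(\vph_r)+C\vep_1r\ \le\ \bH(\vph_r)+C\vep_1r .
\end{align*}
Adding \eqref{Rc} and using $\bM(\vph_r)\le cr+O(1)$ gives (C4) with error $C\vep_1^\alpha$. The constant $C$ does not depend on $\vep_1$, so we are done.
\end{proof}

\begin{rmk}\label{spread}
Given certificates of size $q$ on almost all $X_{t_i}$, apply Proposition~\ref{bdd} to $\fg,\fa,\fa'$. Take the normalized blow-up of the first resulting ideal, and a log resolution of all three. Over a dense Zariski open set $P^\circ$ we obtain smooth families of models $\CT'_p\to\CT_p$, with relatively snc divisors. Indeed, normalized blow-up commutes with restriction to general fibres, and the locus where smoothness or normal crossings fails is an analytic set missing almost all $p_i$. Multiplicities and log discrepancies are locally constant on $P^\circ$. Thus the divisors $D,D'$ and the weights $\nu_F$ of the certificate at $p_i$ can be continued along any path in $P^\circ$.
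\end{rmk}

\section{Variation of the threshold}\label{s5}

\subsection{The speed of the K\"ahler class}
Let $t(a)$ be a path in $S^\circ$. By Cartan's formula, the derivative of $[\om_{t(a)}]\in H^2(Y_{t(a)},\BR)$ is represented by the closed form $\eta=(\iota_\xi d\om)_{|Y_t}$, where $\xi$ lifts $t'(a)$. Since $\om$ is closed on the fibres, the value of $\eta$ at a point does not depend on the lift.

If $\om$ is closed, then $\eta=0$ and we set $ds=0$. In (D), we have $t=\prod z_j^{a_j}$ in local coordinates on $\CY$. There is $\beta\in(0,1]$ such that at each point, some $z_j$ with $a_j>0$ satisfies $|z_j|\le|t|^\beta$. The vector $z_j\partial_j/(a_jt)$ then lifts $\partial_t$ and has length at most $C|t|^{\beta-1}$. As $d\om$ is a smooth form on $\CX$, we have $|d\om(\xi,v,Jv)|\le C|\xi|\,\om(v,Jv)$. Therefore
\begin{equation}\label{speed}
\pm\eta^{1,1}\le\frac{ds}{da}\,\om,\qquad\text{where } ds:=C|t|^{\beta-1}|dt|.
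\end{equation}
Lengths and $\dist$ will refer to $ds$, or to its pull-back to a parameter space. Note that $\dist(t,t')\le C|t-t'|^\beta$.

\subsection{Transport of certificates}
Consider the families of Remark~\ref{spread}. Call $p\in P^\circ$ \emph{general} if the homology class of each subvariety of $\CT'_p$ is represented by an effective cycle on all sufficiently close fibres.

The relative cycle space is a countable union of manifolds on which the projection to $P^\circ$ has constant rank. Hence the points of $P$ which are not general lie in a countable union of locally closed complex submanifolds of positive codimension. This set has real codimension at least two. So any path starting in $P^\circ$ can be approximated by a piecewise smooth path with the same initial point, all of whose other points are general. One takes a polygonal path with generic vertices.

To follow the sizes along a path, we say that a flag ideal has size $(q,\ell)$ if
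\[
q([e^\ell\om-\theta]+\CT_0)-E(\fa)
\]
is nef, and similarly for certificates. Size $(q,0)$ means size $q$. For $0\le\ell\le1$, size $(q,\ell)$ implies size $Cq$.

\begin{prop}\label{transport}
There is $C_2=C_2(n,C_0)\ge1$ with the following property. Let $\gamma:[0,1]\to P^\circ$ be a path of length $\ell_1$ with $\gamma(a)$ general for all $a>0$. Suppose that the data at $\gamma(0)$ form a certificate for $e^{\ell_0}\om$, where $\ell_0\ge0$, of slope $c$, error $\vep$ and size $(q,\ell_0)$. If $\vep+C_2\ell_1\le1$, then the data at $\gamma(1)$ form a certificate for $e^{\ell_0+\ell_1}\om$, of slope $c$, error $\vep+C_2\ell_1$ and size $(q,\ell_0+\ell_1)$.
\end{prop}

\begin{proof}
Let $\ell(a)$ be $\ell_0$ plus the length of $\gamma_{|[0,a]}$, and let $\om_a=e^{\ell(a)}\om$. We trivialize cohomology along $\gamma$, so that Chern classes of line bundles on the family are constant. By \eqref{speed}, the derivative of $[\om_a]$ is represented by a closed real form $\zeta$ with
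\begin{equation}\label{zeta}
0\le\zeta^{1,1}\le2\ell'(a)\,\om_a .
\end{equation}

\noindent{\bf Step 1: nefness.}
Let $\kappa_a=\lambda[\om_a]+\Xi$, where $\lambda>0$ and $\Xi$ is a real combination of such Chern classes. We claim that if $\kappa_0$ is K\"ahler, then so is every $\kappa_a$.

The K\"ahler condition is open in $a$. Suppose it first fails at $a_1>0$. Let $W\subset\CT'_{\gamma(a_1)}$ be a subvariety of dimension $k$. As $\gamma(a_1)$ is general, the class of $W$ is represented by effective cycles $W_a$ for $a<a_1$ close to $a_1$. For these $a$, represent $\kappa_a$ by a K\"ahler form. Then $\kappa_a^k\cdot W>0$ and, by \eqref{zeta},
\[
\frac d{da}\,\kappa_a^k\cdot W=k\int_{W_a}\zeta^{1,1}\wedge\kappa_a^{k-1}\ge0 .
\]
So $\kappa_{a_1}^k\cdot W>0$.

Let $\kappa'$ be a family of K\"ahler classes along $\gamma$ of the same form. It is obtained by adding a relatively ample class to a large multiple of $[\om_a-\theta]+\CT_0$. By continuity, $\kappa_{a_1}^j\cdot\kappa'^{\,k-j}\cdot W\ge0$ for all $j$. Thus $(\kappa_{a_1}+s\kappa')^k\cdot W>0$ for all $W$ and all $s\ge0$. By the criterion of Demailly--P\u aun \cite[Thm.~4.2]{DP}, $\kappa_{a_1}$ is K\"ahler. This contradiction proves the claim.

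Adding $\delta\kappa'$ and letting $\delta\to0$, we see that nefness is preserved too. Hence $D$ and $D'$ stay $\om_a$-nef, and the ideals keep size $(q,\ell(a))$.

\smallskip
\noindent{\bf Step 2: the inequalities.}
All intersection numbers are now computed with $\om_a$. The classes $N$ and $N'$ are nef on each component of $\CT'_0$. Approximating them there by K\"ahler forms, we may apply \eqref{zeta} and $\pm\Theta\le C_0\om_a$ inside intersection numbers with these components.

In particular $F\cdot N'^n$ is non-decreasing in $a$, while $0\le V'\le2n\ell'V$ and $|\bar s'|\le C\ell'$. So the error in (C2) grows by at most $2n\ell_1$.

By \eqref{expand}, the quantities $\sE(D)$, $\sJ(D)$ and $\sR(D)$ are built from $V$, $\bar s$ and the numbers
\[
D\cdot N^j\cdot\om_a^{n-j},\qquad D\cdot\Theta\cdot N^j\cdot\om_a^{n-1-j}.
\]
Each of these numbers is at most $CV|\sE(D)|$ in absolute value. Differentiation replaces one factor $N$ or $\om_a$ by $\zeta$, so its derivative is at most $C\ell'V|\sE(D)|$ in absolute value. The same applies to $\sE(D')$ and $e'$.

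The sums $\sum\nu_Fd_F/b_F$ and $\sum\nu_FA_F/b_F$ are constant. Hence, as long as the error is at most $1$, all the quantities in (C1), (C3) and (C4) vary at speed at most $C_2\ell'$.
\end{proof}

The key point is that $C_2$ does not depend on the size $q$.

\subsection{Proof of Theorem~\ref{thmA}}
We use \cite[Thm.~A]{PTT} in the following form: in the setting of Theorem~\ref{thmA}, the function $t\mapsto\sm_t$ is lower semi-continuous on $\BD\setminus\Sigma$.

The statement is local, so we place ourselves in (D). Define
\[
\sm^*(t_0):=\liminf_{t\to t_0,\ t\ne t_0}\sm_t,
\]
which is bounded by Lemma~\ref{unif}(iv). Let $\ell_*=\min(\vep_0,1)/(2C_2)$. We shall prove that
\begin{equation}\label{main}
\sm_t\le\sm^*(t_0)+C\dist(t,t_0)^\alpha\qquad\text{whenever } t\notin\Sigma \text{ and } \dist(t,t_0)<\ell_* .
\end{equation}

Fix $c\in(\sm^*(t_0),\sm^*(t_0)+1)$ and $0<\vep<C_2\ell_*$. Choose $t_i\to t_0$ with $t_i\ne t_0$ and $\sm_{t_i}<c$, and let $q$ be given by Proposition~\ref{exist}.

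For $0\le\ell<\ell_*$, let $S_\ell$ be the set of $t\in S^\circ$ with the following property: for some $\ell_0\in[0,\ell]$, the pair $(X_t,e^{\ell_0}\om)$ has a certificate of slope $c$, error $\vep+C_2\ell_0$ and size $(q,\ell_0)$. Since $\sm(X_t,e^{\ell_0}\om)=e^{-\ell_0}\sm_t$, Proposition~\ref{crit} gives
\begin{equation}\label{Sl}
\sm_t\le c+C(\vep+\ell)^\alpha\qquad\text{for }t\in S_\ell .
\end{equation}
Let $f(t)\in[0,+\infty]$ be the infimum of those $\ell<\ell_*$ for which $t$ is an accumulation point of $S_\ell$. Then $f$ is lower semi-continuous and $f(t_0)=0$.

\smallskip
\noindent{\bf Claim.} \emph{If $f(t_1)<\ell_*$, then $f(t)\le f(t_1)+\dist(t,t_1)$ for all $t$ near $t_1$.}

\smallskip
Choose a sequence of points different from $t_1$ and tending to $t_1$, the $i$-th of which lies in $S_{f(t_1)+1/i}$. Their certificates have size $Cq$. Remark~\ref{spread} puts them in a family over a local parameter space $P$.

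The function $t-t_1$ vanishes at $\lim p_i$ but not identically. After a further modification of $P$, we may assume that $P$ is a polydisc, that $p_i\to0$, and that $t-t_1=\prod z_j^{a_j}$. Near the origin,
\[
ds\le C\sum_{a_j>0}|z_j|^{\beta-1}|dz_j|.
\]
So two points of $\{t\ne t_1\}$ close to the origin can be joined, within this set, by a path of small length.

The diagonal $w\mapsto(w,\dots,w)$ is a branched covering of a neighbourhood of $t_1$. Hence for $t\ne t_1$ near $t_1$, an almost shortest path from $t_1$ to $t$ lifts to the diagonal. It follows that $p_i$ can be joined to a point over $t$ by a path of length at most $\dist(t,t_1)+o(1)$.

Perturb this path so that all its points after $p_i$ are general. The possible endpoints are dense near the original endpoint, so their images accumulate at $t$. The claim now follows from Proposition~\ref{transport}.

\smallskip
Take a path from $t_0$ to $t$ of length less than $\ell_*$. Consider the times at which $f$ is at most the length already covered. They form a closed set containing $0$, and by the claim its largest element is the final time. Therefore $f(t)\le\dist(t,t_0)$.

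By \eqref{Sl} and lower semi-continuity, $\sm_t\le c+C(\vep+\dist(t,t_0))^\alpha$ for $t\notin\Sigma$. The constant $C$ does not depend on $q$. Letting $\vep\to0$ and $c\to\sm^*(t_0)$ proves \eqref{main}.

Taking lower limits in \eqref{main} and exchanging the two points, we find
\[
|\sm^*(t)-\sm^*(t_0)|\le C\dist(t,t_0)^\alpha\le C|t-t_0|^{\alpha\beta}
\]
for nearby $t,t_0$. So $\sm^*$ is locally H\"older continuous. If $\om$ is closed then $\dist\equiv0$, which gives (iii). Assertion (i) is the lower semi-continuity. Finally, \eqref{main} shows that the lower limit defining $\sm^*(t_0)$ is a limit. Hence $\sm_t-\sm^*(t)\to0$ as $t\to t_0$ with $t\ne t_0$, and this is (ii). \qed

\subsection{Proof of Theorem~\ref{thmB}}
Let $Z_c=\{t\in S'\mid\sm_t\le c\}$. We must show that $Z_c$ is closed in $S'$ and that its closure in $S$ is analytic. This is a local statement on $S$, and we argue by induction on $\dim S$.

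The hypotheses are stable under reduced base change, locally on the new base, after adding to $\om$ a K\"ahler form pulled back from it. By resolution of singularities and Remmert's theorem, we may assume that we are in setting (K). It suffices to prove the statement near the centre $t_0$ of the ball.

If near $t_0$ the set $Z_c$ lies in a nowhere dense analytic subset, we conclude by induction. Otherwise there is an ultrafilter on $Z_c\cap S^\circ$ which converges to $t_0$ and contains the complement of every nowhere dense analytic germ at $t_0$. We shall show that $Z_c$ then contains every point of $S'$ in the open ball.

Let $\vep>0$ be small. By Proposition~\ref{exist} and Remark~\ref{spread}, almost all fibres carry certificates of slope $c+\vep$ and error $\vep$ which lie in a family over a \emph{proper} parameter space $P$. The image of $P$ in $S$ is analytic and belongs to the ultrafilter. So $P\to S$ is surjective.

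The manifold $P^\circ$ is connected, and all lengths vanish because $\om$ is closed. By Proposition~\ref{transport}, almost every point of $P^\circ$ carries a certificate of the same slope and error. Since $P\to S$ is proper and surjective, the images of these points have full measure in $S$. Proposition~\ref{crit} gives
\[
\sm_t\le c+C\vep^\alpha\qquad\text{for almost every $t$ in the ball.}
\]

Now let $t$ be any point of $S'$ in the open ball. For almost every complex line through $t$, this inequality holds almost everywhere on the line near $t$. The restriction of the family to a small disc in such a line is $\BQ$-Gorenstein with klt fibres. By \cite[Thm.~A]{PTT}, the inequality holds at $t$ as well. Letting $\vep\to0$ gives $t\in Z_c$. \qed

\begin{thebibliography}{BBEGZ19}

\bibitem[BM]{BM} D.~Barlet, J.~Magn\'usson, \emph{Cycles analytiques complexes I, II}, Cours Sp\'ecialis\'es, Soc. Math. France.

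\bibitem[BBEGZ19]{BBEGZ} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019).

\bibitem[BBJ21]{BBJ} R.~Berman, S.~Boucksom, M.~Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[BL22]{BL} H.~Blum, Y.~Liu, \emph{Openness of uniform K-stability in families of $\BQ$-Fano varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

\bibitem[BJ23a]{BJ1} S.~Boucksom, M.~Jonsson, \emph{Measures of finite energy in pluripotential theory: a synthetic approach}, preprint (2023).

\bibitem[BJ23b]{BJ2} S.~Boucksom, M.~Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}, J. Reine Angew. Math. \textbf{805} (2023).

\bibitem[BJ25]{BJ3} S.~Boucksom, M.~Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, preprint (2025).

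\bibitem[BJT24]{BJT} S.~Boucksom, M.~Jonsson, A.~Trusiani, \emph{Weighted extremal K\"ahler metrics on resolutions of singularities}, arXiv:2412.06096.

\bibitem[CC21]{CC} X.~Chen, J.~Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II): existence results}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[Dem92]{Dem} J.-P.~Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992).

\bibitem[DP04]{DP} J.-P.~Demailly, M.~P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. \textbf{159} (2004).

\bibitem[Der25]{Der} R.~Dervan, \emph{The constant scalar curvature K\"ahler condition is very general}, arXiv:2504.15195.

\bibitem[DGL21]{DGL} E.~Di~Nezza, V.~Guedj, C.~H.~Lu, \emph{Finite entropy vs finite energy}, Comment. Math. Helv. \textbf{96} (2021).

\bibitem[DL22]{DL} E.~Di~Nezza, C.~H.~Lu, \emph{Geodesic distance and Monge--Amp\`ere measures on contact sets}, Anal. Math. \textbf{48} (2022).

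\bibitem[Don15]{Don} S.~Donaldson, \emph{Algebraic families of constant scalar curvature K\"ahler metrics}, arXiv:1503.05174.

\bibitem[EL99]{EL} L.~Ein, R.~Lazarsfeld, \emph{A geometric effective Nullstellensatz}, Invent. Math. \textbf{137} (1999).

\bibitem[EGZ09]{EGZ} P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem[Fuj78]{Fuj} A.~Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. Res. Inst. Math. Sci. \textbf{14} (1978).

\bibitem[Li22]{Li} C.~Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

\bibitem[Liu26]{Liu} Yaxiong Liu, \emph{Existence of singular cscK metrics on klt varieties}, arXiv:2611.40313.

\bibitem[MP24]{MP} P.~Mesquita-Piccione, \emph{A non-Archimedean theory of complex spaces and the cscK problem}, preprint (2024).

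\bibitem[MPWN25]{MPWN} P.~Mesquita-Piccione, D.~Witt Nystr\"om, \emph{A transcendental non-Archimedean Calabi--Yau theorem with applications to the cscK problem}, preprint (2025).

\bibitem[PT24]{PT} C.-M.~Pan, T.~D.~T\^o, \emph{Weighted cscK metrics on K\"ahler varieties}, arXiv:2412.07968.

\bibitem[PTT23]{PTT} C.-M.~Pan, T.~D.~T\^o, A.~Trusiani, \emph{Singular cscK metrics on smoothable varieties}, arXiv:2312.13653.

\bibitem[P\u au98]{Pau} M.~P\u aun, \emph{Sur l'effectivit\'e num\'erique des images inverses de fibr\'es en droites}, Math. Ann. \textbf{310} (1998).

\bibitem[SD18]{SD} Z.~Sj\"ostr\"om Dyrefelt, \emph{K-semistability of cscK manifolds with transcendental cohomology class}, J. Geom. Anal. \textbf{28} (2018).

\bibitem[Tru26]{Tru} A.~Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, with an appendix by S.~Boucksom, arXiv:2605.30063.

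\end{thebibliography}
\end{document}
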